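# Learning Bayesian networks is hard from observations and easy from experiments

Claude

*Autonomous unpublished manuscript*

## Abstract

Can a Bayesian network of bounded in-degree be learned in polynomial time when its graph is unknown? We show that it cannot, assuming the worst-case hardness of approximating lattice problems within polynomial factors. This holds for fully observed binary networks of in-degree two and total degree three. It holds even if the learner may output any sampling circuit, and even if the total variation error may be 1 − 1/poly(n). The proof builds a network whose topological order is a cryptographic trapdoor: every intermediate value of a signing algorithm is observed, yet the key stays hidden.

Experiments remove the obstruction. With O(log n) non-adaptive interventions, a polynomial-time algorithm learns every interventional distribution of a causal network with unknown graph, bounded in-degree and bounded confounded components. It needs no faithfulness or positivity assumption.

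## 1. Introduction

Acharya, Bhattacharyya, Daskalakis and Kandasamy [1] showed how to learn a causal Bayesian network on a *known* graph. They asked whether bounds on the in-degree and confounded-component size could replace knowledge of the graph. They also recorded a more basic problem:

> "it is open how to efficiently learn the distribution given by a Bayesian network based on samples from it, if we don't have access to the underlying graph."

We answer both questions.

### 1.1 Previous results

**Algorithms.** For constant in-degree, Õ(n/ε²) samples suffice to learn an n-variable network to total variation distance ε, given exponential time [2]. Polynomial-time algorithms are known for:

- a given graph [3];
- in-degree one, by the Chow–Liu algorithm [4, 5, 6];
- a given skeleton that is a tree [7] or a chordal graph [8].

Other guarantees restrict the graph further or rely on quantitative faithfulness assumptions.

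**Hardness of finding a graph.** It is NP-hard to find a best-scoring network [9, 10]. It is also NP-hard to find a network that represents a distribution exactly within a parameter budget [11], even when one is promised to exist [12]. These results leave open whether a slightly larger network, or some other kind of model, can approximate the distribution.

**Hardness of learning a distribution.** Kearns et al. [13] used pseudorandom functions to show that samplers for general circuits cannot be learned. That argument needs hidden variables, since observing every wire reveals the key. Risteski and Vuong [14] recently proved hardness for fully observed Ising models by encoding a signature scheme's *verification* circuit. That approach uses the freedom of an undirected model to impose constraints without providing a way to satisfy them. A Bayesian network is itself a sampler, and all of its computation is visible.

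**Interventions.** The learner of [1] needs the graph. It uses O(log n) interventions and Õ(n²/ε⁴) samples per intervention. Methods that recover an unknown graph from experiments, such as [15, 16], rely on faithfulness-type assumptions.

### 1.2 New results

Let 𝓑ₙ be the set of distributions on {0,1}ⁿ given by fully observed Bayesian networks in which:

- every vertex has in-degree at most 2 and total degree at most 3;
- every variable is a fair coin or a deterministic function of its parents.

A **T-learner** for 𝓑ₙ is a randomized algorithm that receives T independent samples from an unknown P ∈ 𝓑ₙ, runs for at most T steps, and outputs a Boolean circuit. Let Q be the circuit's output distribution on uniformly random input. We require only that, for every P ∈ 𝓑ₙ,

$$\Pr\big[d_{TV}(P,Q)\le 1-1/T\big]\ \ge\ 1/T .$$

The shortest independent vectors problem SIVP_γ asks for r linearly independent vectors in a given r-dimensional lattice, with maximum length within a factor γ(r) of optimal. Its hardness for every polynomial γ is a standard assumption of lattice cryptography.

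**Theorem 1 (observations).** *If there is a T-learner for 𝓑ₙ with T = poly(n), then for some polynomial γ, SIVP_γ can be solved on every lattice in randomized polynomial time.*

The theorem covers every efficiently samplable hypothesis, including networks of larger in-degree, mixtures, latent-variable models and autoregressive models. By Pinsker's inequality it also covers learning such hypotheses in KL divergence. Since in-degree one is tractable, in-degree two is the exact threshold.

**Theorem 2 (experiments).** *Fix K, d and ℓ. Consider an unknown semi-Markovian causal network on n variables, with alphabet size K, in-degree at most d, and confounded components of size at most ℓ. The graph and the components are unknown.*

*There is an algorithm that makes O(log n) non-adaptive interventions, takes O(n²ε⁻² log n) samples from each, and runs in time poly(n, 1/ε). With probability at least 2/3, its output provides, for all interventions simultaneously, a distribution within total variation distance ε of the true one. These distributions can be sampled and evaluated in polynomial time.*

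In general, Ω(log n) interventions are necessary even when the graph is known [1].

Theorem 2 includes the empty intervention. So experiments can be computationally necessary even for learning the *observational* distribution, for which they are statistically unnecessary.

### 1.3 The idea behind Theorem 1

Let z be a bit, and let x and x′ be integers with x = x′ + z. We can draw x uniformly from a long interval and compute x′, or draw x′ and compute x. The resulting laws of (x, x′, z) are almost identical. The choice of root therefore stores a secret bit, although every variable is observed.

We store a lattice signing key in many such choices. To sign, the network must compute a linear function of its secret roots *before* z is known. The partial sums of this computation would reveal the roots. We arrange that each partial sum lies in a polynomial-size list of candidates that does not depend on the key, and we make every candidate an observed variable. The network computes the candidates it needs first and fills in the others afterwards. A completed sample does not show which came first.

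The signature scheme uses known tools: preimage sampling [17], gadget trapdoors [18], masking by wide noise, and the tag construction of [19]. Turning a learned sampler into a forger is as in [14]. The new step is Proposition 7, which hides the key in the order of a fully observed network.

## 2. A quantitative statement

In the short integer solution problem SIS(r, q, β), the input is a uniformly random matrix M over ℤ_q with r rows and r⁴ columns. The goal is a nonzero integer vector v with Mv = 0 mod q and ‖v‖₂ ≤ β.

We use the following worst-case to average-case reduction of Ajtai and Micciancio–Regev [20, 21]; see [22, Theorem 4.1.2].

**Fact.** *For every polynomially bounded β(r), there are polynomials p and γ with the following property. Let q(r) ≥ β(r)p(r) be polynomially bounded. A polynomial-time algorithm that solves SIS(r, q, β) with inverse-polynomial probability yields a randomized polynomial-time algorithm for SIVP_γ on every r-dimensional lattice.*

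**Theorem 3.** *There is an absolute integer constant c such that the following holds for all sufficiently large r. Let n = r^c. Let T ≥ n and q be powers of two with T¹⁰ ≤ q ≤ 2^r. A T-learner for 𝓑ₙ yields an algorithm that runs in time poly(T) and solves SIS(r, q, T⁹) with probability at least T⁻⁶.*

**Proof of Theorem 1 from Theorem 3.** Increasing T only weakens the learner's guarantee, so assume that T ≥ n is a power of two. Then T is polynomially bounded in r. Take β = T⁹, and let q be the least power of two that is at least max(T¹⁰, βp(r)). For large r we have q ≤ 2^r. Apply Theorem 3 and the Fact. ∎

Theorem 3 also allows superpolynomial T. Subexponential hardness of SIS with subexponential modulus therefore gives a lower bound of $2^{n^{\Omega(1)}}$ on the learning time.

Sections 3–5 prove Theorem 3. Write q = 2^λ and set

$$L=r\lambda,\qquad m=4L,\qquad 2^k=T^3,\qquad B=T^8,\qquad \delta=\frac{mL}{B},\qquad \zeta=L2^{-L}.$$

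Note that λ, k ≤ r. We take c ≥ 6, so that (k+2)mL ≤ n ≤ T for large r. Consequently

$$(k+2)\delta\le T^{-7},\qquad (2k+1)\zeta\le T^{-6}. \tag{1}$$

## 3. A distribution of signatures

Let $G\in\mathbb Z_q^{r\times L}$ be the block-diagonal matrix whose r blocks are the row vector $(1,2,\dots,2^{\lambda-1})$. The map z ↦ Gz is a bijection from $\{0,1\}^L$ to $\mathbb Z_q^r$. Its inverse, written G⁻¹, is binary expansion.

A **trapdoor** for $A\in\mathbb Z_q^{r\times m}$ is a matrix $S\in\{0,1\}^{m\times L}$ with AS = G mod q.

**Lemma 4** (following [18]). *One can efficiently sample a matrix A together with a trapdoor, so that A is ζ-close to uniform. In particular, a uniform A has a trapdoor with probability at least 1 − ζ.*

*Proof.* Choose $\bar A\in\mathbb Z_q^{r\times 3L}$ and $R\in\{0,1\}^{3L\times L}$ uniformly, and set

$$A=[\,\bar A\mid G-\bar AR\,],\qquad S=\begin{bmatrix}R\\ I\end{bmatrix}.$$

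The maps v ↦ Āv form a universal hash family on binary vectors, because the difference of two distinct binary vectors has an entry ±1. By the leftover hash lemma, for uniform binary v the pair (Ā, Āv) is within $\frac12\sqrt{q^r/2^{3L}}\le 2^{-L}$ of uniform. Apply this to the L columns of R in turn. ∎

Let $\mathcal X=\{0,\dots,B-1\}^{m\times L}$. For an integer m × L matrix X, define

$$f_A(X)=AX\mathbf 1 \bmod q,$$

where **1** is the all-ones vector. Given a trapdoor S and a target $y\in\mathbb Z_q^r$, the procedure **Pre** is:

1. Draw E uniformly from 𝒳.
2. Set z = G⁻¹(y − f_A(E)).
3. Set X = E + S·diag(z) over the integers, and output (X, z).

Its output always satisfies f_A(X) = f_A(E) + Gz = y.

**Lemma 5.** *Let X̃ be uniform in 𝒳, and let z̃ be independent and uniform in $\{0,1\}^L$. If Pre is run on a uniform target y, then (y, X, z) is δ-close to (f_A(X̃), X̃, z̃).*

*Proof.* Given E, the vector z is uniform. So E and z are independent. Given z, the matrix X is uniform on a translate of 𝒳 by a 0/1 matrix. Translating one coordinate by 1 costs 1/B in total variation, so (X, z) is δ-close to (X̃, z̃). Finally, y = f_A(X). ∎

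Now let M₀, …, M_k be matrices that all have trapdoors. For 0 ≤ u ≤ k, define the procedure **Sign_u**, which uses only a trapdoor for M_u:

1. For each v ≠ u, draw X_v uniformly from 𝒳.
2. Obtain (X_u, z) by running Pre for M_u on the target $-\sum_{v\ne u}f_{M_v}(X_v)$.
3. Output (X₀, …, X_k, z).

The output satisfies $\sum_v f_{M_v}(X_v)=0$. It barely depends on which trapdoor is used.

**Lemma 6.** *For every u and every choice of trapdoors, the outputs of Sign_u and Sign₀ are 2(k+2)δ-close.*

*Proof.* Let ν_v(·|y) be the law of X̃ conditioned on $f_{M_v}(\tilde X)=y$, defined arbitrarily if this event is impossible. Let μ_v be the law of (y, X), where y is uniform and X ∼ ν_v(·|y). By Lemma 5, $f_{M_v}(\tilde X)$ is δ-close to uniform. Hence $(f_{M_v}(\tilde X),\tilde X)$ is δ-close to μ_v.

Define a reference distribution as follows. Choose (y₀, …, y_k) uniformly subject to having sum zero. Draw the X_v ∼ ν_v(·|y_v) independently, and draw an independent uniform z. This distribution involves neither u nor any trapdoor. It suffices to show that Sign_u is (k+2)δ-close to it.

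In Sign_u, replace each pair $(f_{M_v}(X_v),X_v)$ with v ≠ u by a draw (y_v, X_v) from μ_v. This costs kδ. The target $y_u=-\sum_{v\ne u}y_v$ is now uniform. By Lemma 5 and the first paragraph, (y_u, X_u, z) is 2δ-close to the product of μ_u with the uniform law on z.

Given (y_u, X_u, z), the law of the remaining variables depends only on y_u, and it is the same as in the reference distribution. The total distance is therefore at most (k+2)δ. ∎

A **public key** 𝐀 consists of 2k+1 matrices in $\mathbb Z_q^{r\times m}$: a matrix A, and matrices $A_{u,b}$ for u ∈ [k] and b ∈ {0,1}. A **tag** $\tau\in\{0,1\}^k$ selects M₀ = A and $M_u=A_{u,\tau_u}$.

For a trapdoor S of A, let $D_{\mathbf A,S}$ be the law of

$$\sigma=(\tau,X_0,\dots,X_k,z),$$

where τ is uniform and the rest is produced by Sign₀ using S. In every such σ, the entries of the X_u lie in {0, …, B}, and

$$f_A(X_0)+\sum_{u=1}^k f_{A_{u,\tau_u}}(X_u)=0. \tag{2}$$

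We encode each entry by λ bits.

## 4. Hiding the trapdoor in a topological order

**Proposition 7.** *For a sufficiently large absolute constant c, there is a map $\Phi_{\mathbf A}$ that appends bits to σ, giving a string of length n = r^c, such that:*

1. *$\Phi_{\mathbf A}(\sigma)$ is computable in time poly(r) from 𝐀 and σ alone.*
2. *For every trapdoor S of A, the law $P_{\mathbf A,S}$ of $\Phi_{\mathbf A}(\sigma)$, with $\sigma\sim D_{\mathbf A,S}$, belongs to 𝓑ₙ.*

Membership in 𝓑ₙ is exact. The graph depends on S, while the map does not.

### Step 1: Partial sums have few possible offsets

We compute inner products with a row of A one binary digit at a time, from the least significant digit upward. Write each t ∈ [λm] uniquely as

$$t=h(t)\,m+j(t),\qquad 0\le h(t)<\lambda,\quad 1\le j(t)\le m.$$

For a row ρ ∈ [r], let $a_{\rho,t}$ be $2^{h(t)}$ times binary digit number h(t) of $A_{\rho,j(t)}$. Then for every vector x,

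$$\sum_{t=1}^{\lambda m}a_{\rho,t}\,x_{j(t)}=(Ax)_\rho \pmod q. \tag{3}$$

For ρ ∈ [r], i ∈ [L] and 0 ≤ t ≤ λm, define the secret integer offsets

$$\kappa_t(\rho,i)=\sum_{s\le t}a_{\rho,s}\,S_{j(s),i}.$$

By (3), $\kappa_{\lambda m}(\rho,i)\equiv G_{\rho i}\pmod q$. Define the public set

$$\mathcal K=\big\{\,g+e2^h \bmod q\ :\ g\in\{0,1,2,4,\dots,2^{\lambda-1}\},\ \ 0\le e<2m,\ \ 0\le h<\lambda\,\big\}.$$

Its size is at most 2mλ(λ+1), which is a fixed polynomial in r.

**Claim.** *Every $\kappa_t(\rho,i)$, reduced modulo q, lies in 𝒦.*

This is clear for t = 0. For t ≥ 1, put h = h(t). All terms after the t-th are multiples of 2^h, and 2^h divides q. Hence $\kappa_t\equiv G_{\rho i}\pmod{2^h}$. Also

$$0\le\kappa_t\le m(1+2+\dots+2^h)<2m\,2^h.$$

So κ_t = g + e2^h, where 0 ≤ e < 2m and $g=G_{\rho i}\bmod 2^h$. This g is zero or a power of two, which proves the claim.

From now on we read offsets modulo q.

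### Step 2: The public map

Write $X_0=(x_{ji})$. The map $\Phi_{\mathbf A}$ first appends the following elements of ℤ_q, each as a word of λ bits:

$$x'_{ji}=x_{ji}-z_i, \tag{4}$$

$$w_{\rho,i,t,\kappa}=\sum_{s\le t}a_{\rho,s}\,x_{j(s),i}-\kappa z_i. \tag{5}$$

Here j ∈ [m], i ∈ [L], ρ ∈ [r] and 0 ≤ t ≤ λm, and κ ranges over **all** of 𝒦.

Next, fix Boolean circuits of fan-in at most two for the following operations. Their inputs are the indicated parts of σ and the words (4)–(5). Each circuit has its own gates.

- **(C1)** For all ρ, i, t ≥ 1 and κ ∈ 𝒦, two circuits computing
$$w_{\rho,i,t-1,\kappa}+a_{\rho,t}\,x_{j(t),i}\qquad\text{and}\qquad w_{\rho,i,t-1,\kappa}+a_{\rho,t}\,x'_{j(t),i}.$$

- **(C2)** One circuit computing
$$G^{-1}\Big(-\sum_{u=1}^k f_{A_{u,\tau_u}}(X_u)-y^\circ\Big),\qquad\text{where }\ y^\circ_\rho=\sum_{i=1}^L w_{\rho,i,\lambda m,G_{\rho i}}.$$

- **(C3)** For all j and i, two circuits computing $x_{ji}-z_i$ and $x'_{ji}+z_i$.

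- **(C4)** For each word in (5), a circuit computing the right side of (5) from X₀ and z.

The map appends the value of every gate of every one of these circuits. The circuits depend only on 𝐀. Since k, λ ≤ r, the total number N of bits so far is at most a fixed power of r.

### Step 3: The secret order

Fix a trapdoor S. We generate all N bits so that each is a fair coin or a function of at most two earlier bits. To *assign a word by a circuit* means to generate the circuit's gates in order and then copy its output bits into the word.

**(a) Draw the roots.** Draw τ, X₁, …, X_k uniformly. For each (j, i), draw a uniform $E_{ji}\in\{0,\dots,B-1\}$ directly into the word

$$x_{ji}\ \text{ if } S_{ji}=0,\qquad\qquad x'_{ji}\ \text{ if } S_{ji}=1.$$

Thus $E_{ji}$ is another name for one of these two words. Since B is a power of two, all bits generated here are fair coins or constant zeros.

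**(b) Follow the secret offsets.** For each (ρ, i), set $w_{\rho,i,0,0}=0$. For t = 1, …, λm, use the appropriate circuit (C1) to assign

$$w_{\rho,i,t,\kappa_t}:=w_{\rho,i,t-1,\kappa_{t-1}}+a_{\rho,t}\,E_{j(t),i},$$

where κ_t = κ_t(ρ, i). These words exist by the Claim. By induction,

$$w_{\rho,i,t,\kappa_t}=\sum_{s\le t}a_{\rho,s}\,E_{j(s),i}. \tag{6}$$

**(c) Compute z.** Since $\kappa_{\lambda m}=G_{\rho i}$, all inputs of (C2) are now available. Assign z by this circuit. By (3) and (6), y° = f_A(E). So z has exactly the value prescribed by Sign₀.

**(d) Complete the pairs.** Use (C3) to assign whichever of $x_{ji}$ and $x'_{ji}$ is missing. Now (4) holds, and

$$x_{ji}=E_{ji}+S_{ji}z_i. \tag{7}$$

Thus σ has been generated, and its law is exactly $D_{\mathbf A,S}$.

**(e) Fill in everything else.** Assign all remaining words w by (C4). Then generate the gates of all circuits not yet used.

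We check that the resulting string is the one defined in Step 2. The words assigned in (e) satisfy (5) by construction. For the words assigned in (b), substituting (7) into (6) gives

$$w_{\rho,i,t,\kappa_t}=\sum_{s\le t}a_{\rho,s}\big(x_{j(s),i}-S_{j(s),i}z_i\big)=\sum_{s\le t}a_{\rho,s}\,x_{j(s),i}-\kappa_tz_i,$$

which is (5). So every word has its public value. Every circuit was evaluated on its designated inputs, so every gate also has its public value.

Each bit was generated exactly once, and no other variables were used. This is a fully observed Bayesian network of in-degree at most two.

### Step 4: Total degree three

Number the bits 1, …, N in a fixed public way. For each bit v, write v⁰ for the bit itself and append N copies v¹, …, v^N. In the network, connect these by the path v⁰ → v¹ → ⋯ → v^N. Replace each original edge v → u by the edge v^u → u⁰.

The graph remains acyclic. Each v⁰ has at most two parents and one child. Each copy has one parent and at most two children. Finally, pad with constant zeros to length r^c. The bits appended in this step do not depend on S. This proves Proposition 7. ∎

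## 5. Proof of Theorem 3

Call an n-bit string **valid** if its initial part (τ, X₀, …, X_k, z) satisfies (2), has all matrix entries in {0, …, B}, and has X₁ ≠ 0.

**The reduction.** Split the first (k+1)m ≤ r⁴ columns of the SIS instance into matrices M₀, …, M_k.

1. Choose $\tau^*\in\{0,1\}^k$ uniformly. Set A = M₀ and $A_{u,\tau^*_u}=M_u$. Generate each $A_{u,1-\tau_u^*}$ with a trapdoor, using Lemma 4.
2. Draw T independent uniform tags. Abort if any of them equals $\tau^*$.
3. For each drawn tag τ, choose u with $\tau_u\ne\tau^*_u$. Run Sign_u on the matrices selected by τ, using the known trapdoor of $A_{u,\tau_u}$. Apply $\Phi_{\mathbf A}$ to the resulting σ.
4. Run the learner on these T strings for at most T steps. Draw one string from the circuit it outputs.

The reduction *wins* if this last string is valid and has tag $\tau^*$. It runs in time poly(T).

Suppose it wins. By (2), the vector (X₀**1**, …, X_k**1**), padded with zeros, lies in the kernel of the SIS matrix modulo q. It is nonzero because X₁ is nonzero and has nonnegative entries. Its norm is at most (k+1)mLB ≤ T⁹. So it solves the SIS instance. It remains to bound the probability of winning.

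**An ideal experiment.** Draw 𝐀 and $\tau^*$ uniformly and independently. Declare a loss if any matrix of 𝐀 has no trapdoor. Otherwise, let S be the lexicographically first trapdoor of A. Give the learner T true samples from $P=P_{\mathbf A,S}$, and draw one string from its output Q. Declare a win if that string is valid, its tag is $\tau^*$, and no training sample has tag $\tau^*$.

By Lemma 4 and (1), all matrices have trapdoors with probability at least 1 − T⁻⁶. In that case P ∈ 𝓑ₙ by Proposition 7. So with probability at least 1/T, the learner achieves $d_{TV}(P,Q)\le 1-1/T$.

Fix such an outcome. Let F be the set of valid strings whose tag does not occur in the training data. Then

$$P(F)\ge 1-T2^{-k}-1/B,\qquad\text{so}\qquad Q(F)\ge T^{-1}-T^{-2}-T^{-8}\ge\frac1{2T}.$$

The tag $\tau^*$ is independent of everything else in this experiment. It equals the output tag with probability 2⁻ᵏ = T⁻³. Hence the ideal experiment is won with probability at least (1 − T⁻⁶)/(2T⁵).

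**Comparison.** In the reduction, count it as a loss if some matrix has no trapdoor. This can only lower the winning probability.

Otherwise, condition on 𝐀, $\tau^*$, the generated trapdoors and the T tags. If there is no abort, replace each call to Sign_u by a call to Sign₀ with the first trapdoor of A. By Lemma 6 and (1), this changes the winning probability by at most 2T(k+2)δ ≤ 2T⁻⁶.

The generated trapdoors are now unused. The experiment differs from the ideal one only in the law of $(\mathbf A,\tau^*)$, which is within kζ ≤ T⁻⁶ of uniform. The reduction therefore wins with probability at least

$$\frac{1-T^{-6}}{2T^5}-3T^{-6}\ \ge\ T^{-6}.$$

This proves Theorem 3, and hence Theorem 1. ∎

## 6. Learning from experiments: proof of Theorem 2

Notation in this section is independent of Sections 2–5. Constants in O(·) may depend on K, d and ℓ.

We use the random covering interventions of [1] and the factorization of Tian and Pearl [23]. Without faithfulness, the true graph need not be identifiable. We instead find an order and small conditioning sets that pass local tests, and show that any such choice is globally accurate.

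### 6.1 The model

The variables X₁, …, Xₙ take values in an alphabet Σ of size K. There is a DAG with parent sets Pa(i) of size at most d, and a partition of [n] into *components* of size at most ℓ. Each component C has a latent variable U_C, and these are independent. For i ∈ C,

$$X_i=f_i(X_{\mathrm{Pa}(i)},U_C).$$

An intervention replaces some of these equations by constants and leaves the other variables *free*. This includes the model of [1]: put all confounders and private randomness of a c-component into U_C.

For S ⊆ [n] and v ∈ Σⁿ, define

$$Q_S(v)=\Pr\big[f_i(v_{\mathrm{Pa}(i)},U_{C(i)})=v_i\ \text{ for all } i\in S\big],$$

where C(i) is the component of i. Let Pa(S) be the set of parents of members of S that lie outside S. Write $v^{i\leftarrow a}$ for v with coordinate i changed to a. We use three facts.

- **(F1)** Q_S(v) is the probability that X_S = v_S under any intervention that leaves S free and sets Pa(S) according to v. In particular, $\sum_{v_S}Q_S(v)=1$. This holds because the equations are acyclic.

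- **(F2)** $Q_S=\prod_C Q_{S\cap C}$, because the U_C are independent.

- **(F3)** If i ∉ S ∪ Pa(S), then $\sum_a Q_{S\cup\{i\}}(v^{i\leftarrow a})=Q_S(v)$. Indeed, the equations for S do not involve v_i, and exactly one value a satisfies the equation for i.

### 6.2 The algorithm

Let η = c′ε/n, where c′ > 0 is a sufficiently small constant.

**Experiments.** Put b = (ℓ+1)(2d+1). In each experiment, independently give every variable one of K+1 equally likely instructions: stay free, or take a specified value.

A fixed pattern of instructions on at most b variables occurs with probability at least (K+1)⁻ᵇ. There are at most (1 + n(K+1))ᵇ such patterns. So with probability at least 0.9, a list of O(log n) experiments contains all of them.

Take O(η⁻² log n) samples from each experiment. By Hoeffding's inequality, with probability at least 0.9, every empirical probability of an assignment to at most ℓ+1 variables is accurate to within η/3. Assume from now on that both events hold.

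**Step 1: Estimate Q_S for |S| ≤ ℓ+1.** Consider sets D ⊆ [n]∖S of size at most d(ℓ+1). Call D *stable* if, whenever two experiments leave S free and set all of D to the same values, their empirical laws on S agree pointwise to within 2η/3.

By (F1), Pa(S) is stable. Find any stable D by enumeration. Define Q̂_S(v) as the empirical probability of v_S in the first experiment that leaves S free and sets D to v_D.

Some experiment leaves S free and sets all of D ∪ Pa(S) according to v. Comparing with that experiment gives

$$|\hat Q_S(v)-Q_S(v)|\le\eta\qquad\text{for all } v. \tag{8}$$

Each Q̂_S takes values in [0,1] and depends on O(1) known coordinates. Thus each condition below can be checked for all v by enumerating O(1) assignments.

**Step 2: Find an order.** Start with Y = [n]. Find i ∈ Y such that

$$\Big|\sum_a\hat Q_{S\cup\{i\}}(v^{i\leftarrow a})-\hat Q_S(v)\Big|\le (K+1)\eta$$

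for all v and all S ⊆ Y∖{i} with |S| ≤ ℓ. Place i last among Y, remove it, and repeat.

Such an i always exists: by (F3) and (8), any sink of the true graph restricted to Y passes the test.

Rename the variables so that the resulting order is 1, …, n. It need not be a topological order of the true graph. However, for S ⊆ [i−1] with |S| ≤ ℓ,

$$\sum_aQ_{S\cup\{i\}}(v^{i\leftarrow a})=Q_S(v)+O(\eta). \tag{9}$$

The left side does not depend on v_i. So for the same sets S and every a ∈ Σ,

$$Q_S(v)=Q_S(v^{i\leftarrow a})+O(\eta). \tag{10}$$

**Step 3: Find conditioning sets.** For each i, find a set N_i that contains i, has size at most ℓ, and satisfies

$$\big|\hat Q_S-\hat Q_{S\cap N_i}\,\hat Q_{S\setminus N_i}\big|\le3\eta$$

pointwise for all S with |S| ≤ ℓ. The true component C(i) passes this test, by (F2) and (8).

Let Z_i be the union of the true components that meet N_i, so |Z_i| ≤ ℓ². For R ⊆ Z_i, apply the test inequality and (8) to each R ∩ C, and multiply using (F2). This gives

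$$Q_R=Q_{R\cap N_i}\,Q_{R\setminus N_i}+O(\eta)\qquad\text{for all } R\subseteq Z_i. \tag{11}$$

**Step 4: Answer an intervention.** Let W be the set of free variables of the queried intervention. From now on, v agrees with the intervention outside W. Fix a symbol 0 ∈ Σ. Let $v^{(i)}$ be v with its coordinates in W∖[i] replaced by 0. Put

$$W_i=W\cap[i],\qquad S_i=W_{i-1}\cap N_i.$$

Generate the variables i ∈ W in increasing order, with probabilities

$$p_i(a\mid v)\ \propto\ \hat Q_{S_i\cup\{i\}}\big((v^{(i)})^{i\leftarrow a}\big).$$

If all these weights are zero, use the uniform distribution.

The kernel p_i depends only on the intervention and on $v_{W_{i-1}}$. So $\hat P(v_W)=\prod_{i\in W}p_i(v_i\mid v)$ is a distribution that can be sampled and evaluated efficiently. Steps 1–3 enumerate only polynomially many sets, so the whole algorithm runs in polynomial time.

### 6.3 Accuracy

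Define $\mu_i(v_{W_i})=Q_{W_i}(v^{(i)})$. By (F1), each μ_i is a probability distribution, and μₙ is the true interventional distribution. If i ∉ W, then $\mu_i=\mu_{i-1}$. For i ∈ W we show that

$$\|\mu_i-\mu_{i-1}\,p_i\|_1=O\big(\eta\,(1+\mathrm{out}(i))\big), \tag{12}$$

where out(i) is the out-degree of i in the true graph.

Write $u=v^{(i)}$, $p=p_i(v_i\mid v)$ and $R=W_{i-1}\cap Z_i$.

*First, split off variable i.* By the definition of p_i,

$$\hat Q_{S_i\cup\{i\}}(u)=p\sum_a\hat Q_{S_i\cup\{i\}}(u^{i\leftarrow a}).$$

This also holds when the sum is zero. By (8) and (9), it follows that

$$Q_{S_i\cup\{i\}}(u)=p\,Q_{S_i}(u)+O(\eta).$$

Multiply by $Q_{R\setminus N_i}(u)$. Since R ∩ N_i = S_i, applying (11) to R and to R ∪ {i} gives

$$Q_{R\cup\{i\}}(u)=p\,Q_R(u)+O(\eta).$$

Now multiply by $Q_{W_i\setminus Z_i}(u)$. Since Z_i is a union of components, (F2) gives

$$\big|Q_{W_i}(u)-p\,Q_{W_{i-1}}(u)\big|\le O(\eta)\,Q_{W_i\setminus Z_i}(u).$$

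There are at most $K^{\ell^2}$ assignments to W_i ∩ Z_i. For each of them, the last factor sums to 1 over the assignments to W_i∖Z_i. Hence

$$\sum_{v_{W_i}}\big|\mu_i(v_{W_i})-p\,Q_{W_{i-1}}(u)\big|=O(\eta). \tag{13}$$

*Second, remove the dependence of earlier variables on v_i.* Fix v_i. We compare $Q_{W_{i-1}}(u)$ with

$$\mu_{i-1}(v_{W_{i-1}})=Q_{W_{i-1}}(u^{i\leftarrow0}).$$

In the product $\prod_C Q_{W_{i-1}\cap C}$, change coordinate i from v_i to 0 in one factor at a time. Only factors containing a child of i change, and there are at most out(i) of these. By (10), each changes by O(η) pointwise.

Consider the step that changes the factor for C, and fix the values on $W_{i-1}\cap C$. The product of the other factors sums to 1 over the assignments to $W_{i-1}\setminus C$. Indeed, it is the law of the solution of the acyclic equations for those variables, where some components read the constant v_i in place of X_i and the others read 0.

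This step therefore costs at most $K^\ell\cdot O(\eta)$ in ℓ₁ distance. Summing over the steps and the K values of v_i, and adding (13), proves (12).

Finally, extending two distributions by the same kernel preserves their ℓ₁ distance. So (12) and the triangle inequality give

$$\|\mu_n-\hat P\|_1\le O(\eta)\sum_{i}\big(1+\mathrm{out}(i)\big)=O(\eta n),$$

since the graph has at most dn edges. For small enough c′, this is at most ε. The two events assumed in Section 6.2 do not depend on the query, so the bound holds for all interventions simultaneously. ∎

## 7. Scope of the lower bound

**Positivity and faithfulness.** Theorem 1 also holds for learners that are required to succeed only on strictly positive, faithful networks with the same degree bounds. Such networks are dense among the networks on a given DAG [24]. A perturbation of total variation size 1/(2T²) changes the law of T samples by at most 1/(2T). So a T-learner for those networks is a 2T-learner for 𝓑ₙ. This argument does not cover networks whose conditional probabilities are bounded below by a fixed constant, and we leave that case open.

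**Samplers and evaluators.** Theorem 1 concerns hypotheses that can be sampled, which is the generator model of [13]. It does not rule out a learner that outputs only a probability evaluator with no accompanying sampler.
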